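\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Ques}{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Step}{Step}
\newtheorem{Stp}{Step}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Chow stability and Calabi-Yau degenerations]
{Asymptotic Chow stability and degenerations of Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

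\begin{abstract}
A degenerating family of polarized Calabi-Yau manifolds has a Chow
semistable limit for each large power of the polarization. We show that
these limits need not stabilize. In every dimension at least three, there
is a family of strict Calabi-Yau manifolds each of whose fillings, over any
base change, is Chow unstable for all large powers.

For abelian varieties we give a complete criterion: an asymptotically Chow
semistable filling exists exactly when the monodromy form is matroidal.
We also show that the non-archimedean balanced metrics of a maximally
degenerate K3 surface need not approximate its non-archimedean Calabi-Yau
metric.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and motivation}

By the theorems of Yau \cite{Yau} and Donaldson \cite{Don}, a polarized
Calabi-Yau manifold $(X,L)$ is Chow stable in its embedding by $L^{m}$ for
$m\gg 0$. Hence geometric invariant theory attaches a semistable limit to
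any degenerating family of them, once the exponent $m$ is chosen. For curves
of higher genus, the corresponding limit does not depend on $m\gg0$ \cite{Mum}.
Koll\'ar asked whether this persists for canonically polarized varieties,
and Wang and Xu \cite{WX} showed that it does not: there is no
``asymptotic GIT compactification''. This paper treats the same problem
when the canonical class is trivial.

Let $R$ be the local ring of a smooth complex curve at a closed point, with
uniformizer $t$ and fraction field $K$. Let $X$ be a smooth, projective,
geometrically connected $K$-variety of dimension $n$ with
$\omega_{X}\simeq\OO_{X}$, and let $L$ be an ample line bundle. We call $X$
{\it strict} if $H^{i}(X,\OO_{X})=0$ for $0<i<n$.

A {\it model} $(\X,\LL)$ of $(X,L)$ consists of a flat projective extension
$\X$ of $X$ over some finite base change of $R$, and an ample line bundle
$m_{0}\LL$ extending some power $L^{m_{0}}$. Nothing is assumed on the
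singularities of $\X$. The model is {\it asymptotically semistable} if
$(\X_{0},m\LL|_{\X_{0}})$ is Chow semistable for all large multiples $m$ of
$m_{0}$. It is {\it weakly asymptotically semistable} if this holds for
infinitely many $m$ (cf.\ \cite[Definition 1]{WX}).

\begin{Ques}[Asymptotic semistable reduction]\label{Q}
Does $(X,L)$ always have a model which is asymptotically semistable, at least
weakly?
\end{Ques}

The method of \cite{WX} uses that the KSBA model is the {\it only}
minimizer of the CM degree, so that a single candidate has to be
destabilized. For Calabi-Yau varieties, every filling which is
semi-log-canonical with trivial canonical class minimizes the CM degree
(cf.\ \cite[\S 2.2]{Od.gal}). Unless the limit is klt, base changes produce
infinitely many such candidates, and one has to decide between all of them.

Here are the closest results we know. Nakamura \cite{Nak} used Heisenberg
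groups to find GIT limits of abelian varieties for a {\it fixed} exponent.
Goto \cite{Goto} described such limits for every exponent in the totally
degenerate case, as non-archimedean balanced metrics. Chow stability of K3
surfaces with ADE singularities is treated by Z.~Li \cite{Li}. As far as we
know, Question~\ref{Q} has remained open, for abelian varieties as well.

\subsection{Results on the limits}

The answer is negative in every dimension $n\ge 3$.

\begin{Thm}[A weaker version of Theorem~\ref{strict}]\label{A}
For each $n\ge 3$, there is a strict polarized Calabi-Yau $n$-fold over $K$
with no weakly asymptotically semistable model.
\end{Thm}

Semistability of all high Hilbert points implies Chow semistability, so the
same examples rule out asymptotically Hilbert semistable models.

For abelian varieties we can say exactly when the answer is positive. Call a
positive definite quadratic form $Q$ on a lattice $M$ of rank $r$
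{\it matroidal} (cf.\ \cite{MV}) if
$$Q=\sum_{i}\lambda_{i}w_{i}^{2},\qquad \lambda_{i}>0,\quad
0\neq w_{i}\in{\rm Hom}(M,\Z),$$
where any $r$ linearly independent $w_{i}$ form a basis of ${\rm Hom}(M,\Z)$.

\begin{Thm}\label{B}
Let $(X,L)$ be a polarized abelian variety over $K$, with monodromy form $Q$
(see \S\ref{unif}). The following are equivalent.
\begin{enumerate}
\item\label{B1} $(X,L)$ has a weakly asymptotically semistable model.
\item\label{B2} $(X,L)$ has an asymptotically semistable model.
\item\label{B3} $Q$ is matroidal.
\end{enumerate}
These conditions hold whenever the toric rank is at most $3$. They fail for
some $(X,L)$ in each dimension at least $4$.
\end{Thm}

Our last result concerns metrics. For a maximally degenerate Calabi-Yau
variety, Goto \cite[\S 1]{Goto} expects the non-archimedean balanced metrics
to approximate the non-archimedean Calabi-Yau metric of \cite{BFJ}, in
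analogy with \cite{Don}. He proves uniform convergence for abelian varieties.
This fails for K3 surfaces, in an example where the limits do stabilize.

\begin{Thm}\label{C}
Let $X=\{x_{0}x_{1}x_{2}x_{3}+tF=0\}\subset\PP^{3}_{K}$ for a general quartic
$F$, and let $L=\OO(1)$. The union of the four coordinate planes is Chow
polystable for every exponent. No sequence of non-archimedean balanced
metrics on $L$ converges uniformly to the non-archimedean Calabi-Yau metric.
\end{Thm}

The proofs of the first two theorems go as follows.
\begin{itemize}
\item (\S\ref{sec2}) Semistable limits minimize the Chow height. Its term
of order $m^{-1}$ forces every component of a weakly asymptotically
semistable model to lie on the essential skeleton.
\item (\S\ref{sec3}) In our strict examples, the remaining models correspond
to probability measures on finitely many rational points of an interval. The
term of order $m^{-2}$ is minimized only at {\it irrational} points.
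\item (\S\ref{sec4}) For abelian varieties, the remaining models correspond
to periodic polyhedral decompositions. Averaging a minimizer over translations
shows that the Delaunay decomposition is a hyperplane arrangement.
\end{itemize}

As in \cite{WX}, our statements concern the polarized limits. We do not
compare the GIT quotients as abstract varieties. We also leave
Question~\ref{Q} open for K3 surfaces in general.

\section{Chow heights of models}\label{sec2}

\subsection{The minimizing property}

Fix an algebraic closure $\bar K$ and a valuation
$\ord\colon\bar K^{*}\to\Q$ extending that of $R$, with $\ord t=1$ and
valuation ring $\bar R$. All base changes are taken inside $\bar K$. Put
$V_{m}=H^{0}(X,L^{m})\otimes\bar K$ and $N_{m}=\dim V_{m}$. Since
$\omega_{X}$ is trivial,
\begin{equation}\label{Nm}
N_{m}=\frac{(L^{n})}{n!}\,m^{n}\bigl(1+O(m^{-2})\bigr).
\end{equation}
A {\it lattice} in $V_{m}$ is the $\bar R$-span of a basis. If
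$\Lambda'=g\Lambda$, we write $[\Lambda:\Lambda']=\ord\det g$. We fix reference
lattices $\Lambda^{0}_{m}\subset V_{m}$ and put
$$\mu_{m}(\Lambda)=\frac{[\Lambda:\Lambda^{0}_{m}]}{mN_{m}}.$$

\begin{Def}
\begin{enumerate}
\item A {\it graded system} $\Lambda_{\bullet}$ is a collection of lattices
$\Lambda_{m}\subset V_{m}$, for all large multiples $m$ of some integer, such
that $\Lambda_{m}\Lambda_{l}\subset\Lambda_{m+l}$ and
$\mu_{\infty}(\Lambda_{\bullet})=\lim_{j}\mu_{j!}(\Lambda_{j!})$ exists. We put
$$H_{m}(\Lambda_{\bullet})=\mu_{\infty}(\Lambda_{\bullet})-\mu_{m}(\Lambda_{m}).$$
For a model we take $\Lambda_{m}(\X)=H^{0}(\X,m\LL)\otimes\bar R$, and write
$\mu_{\infty}(\X)$ and $H_{m}(\X)$.
\item Let $L^{m}$ be very ample and let $\Lambda\subset V_{m}$ be a lattice.
The closure $\X_{\Lambda}$ of $X$ in $\PP(\Lambda)$ is a model. We denote the
cycle of its central fiber by $Z(\Lambda)$. The {\it Chow height} of
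$\Lambda$ is
$$h_{m}(\Lambda)=\mu_{\infty}(\X_{\Lambda})-\mu_{m}(\Lambda).$$
\end{enumerate}
\end{Def}

We always choose the reference lattices so that $\mu_{\infty}$ exists for one
model. It then exists for all models, because
$[\Lambda_{m}(\X):\Lambda_{m}(\X')]$ is a polynomial of degree at most $n+1$
for large divisible $m$. Another such choice shifts all heights of exponent
$m$ by the same constant.

For a graded system, the image of ${\rm Sym}^{j}\Lambda_{m}$ lies in
$\Lambda_{jm}$. Hence
\begin{equation}\label{hH}
h_{m}(\Lambda_{m})\le H_{m}(\Lambda_{\bullet}).
\end{equation}
Equality holds for the system of a model on which $m\LL$ is very ample.

The next lemma is known. We recall the proof to fix the signs.

\begin{Lem}[{cf.\ \cite{Zh}, \cite[\S 2]{WX}}]\label{min}
If $Z(\Lambda)$ is Chow semistable, then $h_{m}(\Lambda)\le h_{m}(\Lambda')$
for every lattice $\Lambda'\subset V_{m}$. Equality holds if and only if
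$Z(\Lambda')$ is also Chow semistable.
\end{Lem}

\begin{proof}
The Chow form of $X$ is a polynomial function on $V_{m}^{n+1}$ of total degree
$D=(n+1)m^{n}(L^{n})$. Write it in a basis of $\Lambda$, let $o(\Lambda)$ be
the least valuation of a coefficient, and let $C_{\Lambda}$ be the form divided
by such a coefficient. Then $C_{\Lambda}$ reduces to the Chow form of
$Z(\Lambda)$. The Chow line bundle is the leading term of the
Knudsen-Mumford expansion \cite{KM}, which means here that
$$o(\Lambda')-o(\Lambda)
=mD\bigl(\mu_{\infty}(\X_{\Lambda})-\mu_{\infty}(\X_{\Lambda'})\bigr).$$
Let $I$ be a homogeneous ${\rm SL}$-invariant of degree $e>0$ which does not
vanish on the Chow form of $X$. A change of basis $g$ multiplies $I$ by
$(\det g)^{eD/N_{m}}$. Therefore
$$\ord I(C_{\Lambda'})-\ord I(C_{\Lambda})
=emD\bigl(h_{m}(\Lambda')-h_{m}(\Lambda)\bigr).$$
Both valuations on the left are non-negative, and $Z(\Lambda)$ is semistable
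exactly when $\ord I(C_{\Lambda})=0$ for some $I$. The lemma follows.
\end{proof}

\subsection{Reduction to log canonical places}

Call a model {\it reduced} if $\X$ is normal and $\X_{0}$ is reduced. Base
change preserves this property and the set of components $E$ of $\X_{0}$.
For $\theta\in V_{m}$, let $v_{E}(\theta)\in\Q\cup\{\infty\}$ be its order
along $E$ as a section of $m\LL$, normalized by $v_{E}(t)=1$. Then
\begin{equation}\label{val}
\Lambda_{m}(\X)=\{\theta\in V_{m}\mid v_{E}(\theta)\ge 0\text{ for all }E\}.
\end{equation}
After a base change $\LL$ is an integral Weil divisor, so \eqref{val} defines
a lattice for {\it every} $m$. We use it in this way.

By semistable reduction and \cite{Fuj}, after a base change $X$ extends to a
projective $\Q$-factorial $\mathcal{W}$ with $(\mathcal{W},\mathcal{W}_{0})$ dlt
and with trivial relative canonical sheaf. Let $\Omega$ be a generator of this
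sheaf. For a component $E$ of a reduced model, let $A(E)$ be the order of
$\Omega$ along $E$ as a relative $n$-form, normalized as above. This is a
positive multiple of the log discrepancy of $E$ for the base change of
$(\mathcal{W},\mathcal{W}_{0})$. So $A(E)\ge 0$.

We call $E$ {\it essential} if $A(E)=0$. This means that $E$ is a point of the
essential skeleton, and it does not depend on $\mathcal{W}$ \cite{NX}. Put
$$\Ent(\X)=\frac{1}{(L^{n})}\sum_{E}A(E)\,(\LL^{n}\cdot E)\ \ge 0.$$
Some reduced model has $\Ent=0$. Indeed, let $D$ be the closure in
$\mathcal{W}$ of a general member of a very ample $|L^{m_{0}}|$. The log
canonical model of $(\mathcal{W},\epsilon D)$ exists for $0<\epsilon\ll 1$ by
\cite{BCHM}, and its components are among those of $\mathcal{W}_{0}$.

The following proposition combines the passage from Chow heights to CM degrees
in \cite{WX} with Odaka's description of the degenerations with vanishing
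Donaldson-Futaki invariant by log canonical places \cite[\S 2.1]{Od.ops}
(cf.\ also \cite[\S 2.2]{Od.gal}).

\begin{Prop}\label{ess}
Suppose $(X,L)$ has a weakly asymptotically semistable model. Then it has a
reduced model $\X$, with only essential components, such that for infinitely
many $m$
\begin{equation}\label{opt}
H_{m}(\X)\le H_{m}(\Lambda_{\bullet})
\end{equation}
for every graded system $\Lambda_{\bullet}$ having a term of degree $m$.
\end{Prop}

\begin{proof}
The given model satisfies \eqref{opt} by Lemma~\ref{min} and \eqref{hH}. After
a base change its normalization is reduced. Normalization enlarges
$\Lambda_{m}$ with index $O(m^{n})$, so it preserves $\mu_{\infty}$ and does not
increase $H_{m}$. We thus obtain a reduced model $\X$ satisfying \eqref{opt}.

Let $\X'$ be a reduced model with $\Ent(\X')=0$. We may assume that both models
are defined over the same base, of ramification index $e$ over $R$, and that
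$\LL$ and $\LL'$ are integral. Extend them to normal projective families
$\bar\X,\bar\X'$ over a complete curve, with $\Q$-Cartier integral extensions of
$\LL,\LL'$, in the same way away from the given point. For $m\gg 0$,
$$e\,[\Lambda_{m}(\X):\Lambda_{m}(\X')]
=\chi(\bar\X,m\LL)-\chi(\bar\X',m\LL').$$
On a normal projective variety we have
$$\chi(\bar\X,m\LL)=\frac{(\LL^{n+1})}{(n+1)!}m^{n+1}
-\frac{(K_{\bar\X}\cdot\LL^{n})}{2\,n!}m^{n}+O(m^{n-1}).$$
Represent both relative canonical divisors by ${\rm div}(\Omega)$ and divide by
$mN_{m}$. By \eqref{Nm},
$$H_{m}(\X)-H_{m}(\X')=\frac{\Ent(\X)}{2m}+O(m^{-2}).$$
Now \eqref{opt} gives $\Ent(\X)=0$. As $\LL$ is ample, all $A(E)$ vanish.
\end{proof}

\section{Testing strict Calabi-Yau degenerations}\label{sec3}

Let $n\ge 3$ and $k=n-2$. We work in $\PP^{k}\times\PP^{3}\times\PP^{1}$, with
coordinates $s$, $u$ and $z=(z_{0},z_{1})$. Take a general form $F(s,u)$ of
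bidegree $(k+1,2)$ and general quadrics $q,q_{0},q_{1}$ in $u$. Define $\Y$
over $R$ by
\begin{equation}\label{fam}
F=0,\qquad z_{0}z_{1}q+t(z_{0}^{2}q_{0}+z_{1}^{2}q_{1})=0.
\end{equation}
Let $X$ be its generic fiber, and let $L=\OO(1,6,\ell)$ with $\ell\ge 3$.

\begin{Thm}\label{strict}
$X$ is a strict Calabi-Yau $n$-fold. For infinitely many $\ell$, the pair
$(X,L)$ has no weakly asymptotically semistable model. For $n=3$ one can take
$\ell=129$.
\end{Thm}

\begin{proof}
\begin{Step}[The skeleton]
Put $V=\{F=0\}\subset\PP^{k}\times\PP^{3}$ and $S=V\cap\{q=0\}$. Both are smooth
and connected. We have
$$\Y_{0}=(V\times\{z_{0}=0\})\cup(S\times\PP^{1})\cup(V\times\{z_{1}=0\}).$$
The family is semistable except along $t=z_{0}=q=q_{1}=0$ and
$t=z_{1}=q=q_{0}=0$. There it is locally the product of $\{xy+tw=0\}$ with a
smooth germ. Hence $X$ is smooth and $(\Y,\Y_{0})$ is dlt. The relative
canonical sheaf is trivial by adjunction. Since $\OO(-k-1,-2)$ is acyclic,
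$\OO_{V\times\PP^{1}}$ has no higher cohomology. As $X$ is anticanonical in
$V\times\PP^{1}$, Serre duality shows that it is strict.

Put $\zeta=z_{0}/z_{1}$. Near the generic point of $S\times\{z_{0}=0\}$, the
function $t$ is a unit times $\zeta q$, and similarly at the other double locus.
So the log canonical places of the base changes of $(\Y,\Y_{0})$ are the
monomial valuations $v_{\sigma}$, $\sigma\in[-1,1]\cap\Q$, with
$$v_{\sigma}(t)=1,\qquad v_{\sigma}(\zeta)=\sigma,\qquad
v_{\sigma}(q)=1-|\sigma|.$$
For $|\sigma|<1$, the center of $v_{\sigma}$ on $V$ is $S$, and the residue of
$t^{-\sigma}\zeta$ is transcendental over $\C(S)$.
\end{Step}

\begin{Step}[A diagonalizing basis]
We write down a basis of $V_{m}$ adapted to all $v_{\sigma}$ at once. This is
an explicit instance of the valuatively independent bases of \cite{BlL}.

Put $T=\ell+6$ and $B=3m$. For an integer $0\le p\le mT$, let $W_{p}$ be a
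space of forms in $(s,u)$ of bidegree $(m,\,2\min\{p,B,mT-p\})$ which maps
isomorphically to that graded piece of $\C[s,u]/(F,q)$. This ring is a
complete intersection, generically reduced, and has no component inside
$\{s=0\}\cup\{u=0\}$. So it is a domain, and no nonzero element of $W_{p}$
vanishes on $S$. Define
$$\Theta_{p}=
\begin{cases}
z_{1}^{m\ell-i}(z_{1}q+tz_{0}q_{0})^{i} & (p=B-i,\ i\ge 0),\\
z_{0}^{p-B}z_{1}^{m\ell+B-p} & (B\le p\le B+m\ell),\\
z_{0}^{m\ell-i}(z_{0}q+tz_{1}q_{1})^{i} & (p=B+m\ell+i,\ i\ge 0).
\end{cases}$$
Modulo $t$, the spaces $\Theta_{p}W_{p}$ give a direct sum decomposition of the
degree $(m,6m,m\ell)$ part of $\C[s,u,z]/(F,z_{0}z_{1}q)$. By Serre vanishing and
Nakayama's lemma, $V_{m}=\bigoplus_{p}\bar K\otimes\Theta_{p}W_{p}$ for
$m\gg 0$.

By \eqref{fam}, in the three cases $\Theta_{p}/z_{1}^{m\ell}$ is equal on $X$ to
$$\zeta^{p-B}(-tq_{1})^{i},\qquad \zeta^{p-B},\qquad \zeta^{p-B}(-tq_{0})^{i}.$$
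The exponent of $t$ is $m\psi_{0}(p/m)$, where
$\psi_{0}(x)=\max\{3-x,\,0,\,x-3-\ell\}$. Trivialize $L$ rationally by
$z_{1}^{\ell}g$, where $g$ has bidegree $(1,6)$ and does not vanish identically
on $S$. For bases $\{w_{p,j}\}_{j}$ of $W_{p}$ and $c_{p,j}\in\bar K$, we obtain
\begin{equation}\label{diag}
v_{\sigma}\Bigl(\sum c_{p,j}\Theta_{p}w_{p,j}\Bigr)
=\min_{p,j}\bigl\{\ord c_{p,j}+m\psi_{0}(p/m)+\sigma(p-B)\bigr\}.
\end{equation}
Indeed, for $|\sigma|<1$ the leading terms cannot cancel, by the last assertion
of Step 1. The case $\sigma=\pm1$ follows because monomial valuations depend
continuously on their weights.
\end{Step}

\begin{Step}[Models as measures]\label{meas}
Take finitely many rational pairs $(\sigma_{i},\gamma_{i})$ with
$|\sigma_{i}|\le 1$. By \eqref{diag}, the conditions
$v_{\sigma_{i}}(\theta)\ge m\gamma_{i}$ define the multiplicative family of
lattices
\begin{gather*}
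\Lambda_{m}[\psi]=\bigoplus_{p}t^{m(\psi-\psi_{0})(p/m)}\bar R\otimes
\Theta_{p}W_{p},\\
\psi(x)=\max_{i}\{\gamma_{i}-\sigma_{i}(x-3)\}.
\end{gather*}
By \eqref{val}, every reduced model with only essential components is of this
form. Take $\Lambda_{m}[0]$ as reference lattices. Put $d(p)=\dim W_{p}$ and
$$\langle\psi\rangle_{m}=\frac{1}{N_{m}}\sum_{p}d(p)\,\psi(p/m),\qquad
\langle\psi\rangle_{\infty}=\lim_{m}\langle\psi\rangle_{m}.$$
The limit exists by the formula for $d(p)$ in the next step. Then
$$H_{m}(\Lambda_{\bullet}[\psi])
=\langle\psi\rangle_{m}-\langle\psi\rangle_{\infty}.$$
Write $\Delta_{m}(y)$ for the right hand side when $\psi(x)=|x-y|$. For rational
$y$ this function is among the above, with $\sigma_{i}=\pm1$.

Any $\psi$ as above is convex, with slopes in $[-1,1]$ and rational break
points. So on $[0,T]$ it is a constant plus $\sum_{j}\pi_{j}|x-y_{j}|$, where
$y_{j}\in[0,T]\cap\Q$, $\pi_{j}>0$ and $\sum\pi_{j}=1$. Hence
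\begin{equation}\label{aff}
H_{m}(\Lambda_{\bullet}[\psi])=\sum_{j}\pi_{j}\Delta_{m}(y_{j}).
\end{equation}
\end{Step}

\begin{Step}[The second order term]
Put $P_{+}=\binom{m+k}{k}$, $P_{-}=\binom{m-1}{k}$, $\alpha=P_{+}+P_{-}$ and
$\delta=P_{+}-P_{-}$. The ring $\C[u]/(q)$ has dimension $(j+1)^{2}$ in degree
$j$. So $d(0)=P_{+}$, and for $1\le p\le B$,
$$d(p)=P_{+}(2p+1)^{2}-P_{-}(2p-1)^{2}=\delta(4p^{2}+1)+4\alpha p.$$
Moreover $d(p)=d(B)$ for $B\le p\le B+m\ell$, and $d(mT-p)=d(p)$. Comparing
second differences and the values at $0$ and $1$, we find for $0\le P\le B+1$
$$G(P):=\sum_{p\le P}(P-p)d(p)
=\frac{\delta(2P^{4}+P^{2})+\alpha(4P^{3}-P)}{6}.$$
Consequently
\begin{align*}
N_{m}&=G(B+1)-G(B-1)+m\ell\,d(B)\\
&=\delta(72m^{3}+10m)+\alpha(36m^{2}+1)+m\ell\,d(B).
\end{align*}

Let $e_{i}$ be the elementary symmetric functions of $1,\dots,k$. Put
$a=e_{1}\ge 1$ and $\epsilon=e_{2}-e_{3}/e_{1}\ge 0$. From
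$k!\,P_{\pm}=\prod_{j=1}^{k}(m\pm j)$ we get
$$a\alpha/\delta=m\bigl(1+\epsilon m^{-2}+O(m^{-4})\bigr).$$
Therefore, for $y\in[0,3]\cap\frac1m\Z$,
\begin{align*}
\frac{a\,G(my)}{\delta m^{4}}&=\frac{ay^{4}+2y^{3}}{3}
+\frac{4\epsilon y^{3}+ay^{2}-y}{6m^{2}}+O(m^{-4}),\\
\frac{a\,d(B)}{\delta m^{2}}&=\rho+\frac{\rho'}{m^{2}}+O(m^{-4}),\qquad
\frac{aN_{m}}{\delta m^{3}}=\nu+\frac{\nu'}{m^{2}}+O(m^{-4}),
\end{align*}
where
\begin{align*}
\rho&=36a+12, & \nu&=72a+36+\ell\rho,\\
\rho'&=a+12\epsilon, & \nu'&=10a+1+36\epsilon+\ell\rho'.
\end{align*}

Let $my$ be an integer. If $0\le y\le 3$, then $\langle x\rangle_{m}=T/2$ gives
$$\langle|x-y|\rangle_{m}=\frac{2G(my)}{mN_{m}}+\frac{T}{2}-y.$$
If $3\le y\le T-3$, then second differences and the symmetry give
$$\langle|x-y|\rangle_{m}=\langle|x-3|\rangle_{m}
-\frac{m\,d(B)}{N_{m}}(y-3)(T-3-y).$$
Put $\kappa=\nu'/\nu$. We conclude that, uniformly for
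$y\in[0,T]\cap\frac1m\Z$,
\begin{equation}\label{exp}
3\nu m^{2}\Delta_{m}(y)=\varphi(y)+O(m^{-2}).
\end{equation}
Here $\varphi$ is the continuous function with $\varphi(T-y)=\varphi(y)$ and
$$\varphi(y)=
\begin{cases}
-y+ay^{2}+4\epsilon y^{3}-2\kappa(2y^{3}+ay^{4}) & (0\le y\le 3),\\
\varphi(3)+3(\kappa\rho-\rho')(y-3)(T-3-y) & (3\le y\le T-3).
\end{cases}$$
\end{Step}

\begin{Step}[Irrationality]
We show that, for suitable $\ell$, every minimum point of $\varphi$ is
irrational.

Since $10a+1+36\epsilon>3\rho'$ and $72a+36<3\rho$, the number $\kappa$ is a
non-constant M\"obius function of $\ell$ which decreases to $\rho'/\rho$. In
particular $\varphi\ge\varphi(3)$ on $[3,T-3]$. Moreover
$$\lim_{\ell\to\infty}\varphi(3)=-3+\frac{27a(a+12\epsilon)}{6a+2}
\ \ge\ \frac38 .$$
Suppose $\varphi(3)\ge 0$, which thus holds for large $\ell$. As
$\varphi(0)=0$ and $\varphi'(0)=-1$, the minimum is negative. Up to the symmetry,
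a minimum point is then a critical point $y\in(0,3)$, so that
\begin{equation}\label{crit}
\kappa=\frac{12\epsilon y^{2}+2ay-1}{4y^{2}(3+2ay)}.
\end{equation}
The right hand side has a double pole at $0$. Hence \eqref{crit} reads
$\ell=f(y)$ for some $f\in\Q(y)$ of degree at least $2$. By Hilbert's
irreducibility theorem, infinitely many positive integers $\ell$ lie outside
$f(\Q)$. All large $\ell$ among them have the required property.

For $n=3$ and $\ell=129$ we have $a=1$, $\epsilon=0$,
$\kappa=140/6300=1/45$ and $\varphi(3)=0$. With $\xi=2y$, equation \eqref{crit}
becomes
\begin{equation}\label{cubic}
\xi^{3}+3\xi^{2}-45\xi+45=0.
\end{equation}
It has no root modulo $7$, hence no rational root.
\end{Step}

\begin{Step}[Conclusion]
Take such an $\ell$, and suppose there is a weakly asymptotically semistable
model. By Proposition~\ref{ess} and \eqref{aff}, there are fixed rational $y_{j}$
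and weights $\pi_{j}$ such that, for infinitely many $m$,
$$\sum_{j}\pi_{j}\Delta_{m}(y_{j})\le
\min\bigl\{\Delta_{m}(y)\mid y\in[0,T]\cap\tfrac1m\Z\bigr\}.$$
Between two consecutive points of $\frac1m\Z$, the function
$y\mapsto\langle|x-y|\rangle_{m}$ is affine, while
$y\mapsto\langle|x-y|\rangle_{\infty}$ is convex. So $\Delta_{m}(y_{j})$ is at
least the smaller of the values of $\Delta_{m}$ at the two neighbouring points.
Letting $m\to\infty$ and using \eqref{exp}, we get
$\sum_{j}\pi_{j}\varphi(y_{j})\le\min\varphi$. Thus the rational numbers $y_{j}$
are minimum points of $\varphi$, which is a contradiction.
\end{Step}
\end{proof}

\begin{Rem}
For $n=3$ and $\ell=129$, the real class $L_{\xi}=\OO(1,\xi)$ on $V$ satisfies
$$\frac{(c_{2}(V)-c_{1}(V)^{2})\cdot L_{\xi}}{(L_{\xi}^{3})}
=\frac{4(\xi-1)}{2\xi^{2}(\xi+3)},\qquad\text{while}\qquad
\frac{c_{2}(X)\cdot L}{(L^{3})}=\frac{2}{45}.$$
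Equation \eqref{cubic} says that these two ratios agree. So the optimal limit
would contain $V$ with an irrational polarization.
\end{Rem}

\section{Semistable reduction for abelian varieties}\label{sec4}

\subsection{Preliminary remarks}\label{unif}

Let $(X,L)$ be a polarized abelian variety. We work over the completion
$\mathbb{K}$ of $\bar K$, which does not change the set of lattices. We recall
the uniformization theory of \cite{BL, FC}, in the valuative form given in
\cite{FRSS, dJS}.

We have $X^{\rm an}=G^{\rm an}/Y$, where $G$ is an extension of an abelian
variety $B$ with good reduction by a torus. Let $M$ be the character lattice
of the torus. Its rank $r$ is the {\it toric rank}. The polarization embeds $Y$
in $M$ with finite index. The {\it monodromy form} is the positive definite
rational quadratic form $Q$ on $M_{\R}$ with $2Q(y)=b(y,y)$ for $y\in Y$, where
$b\colon Y\times M\to\Q$ is the monodromy pairing.

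The pullback of $L$ to $G$ comes from an ample line bundle $N$ on $B$. A section
$\theta\in V_{m}$ has a Fourier expansion
$\theta=\sum_{x\in\frac1mM}\theta_{x}$, where $\theta_{x}$ is a section of the
twist of $N^{m}$ by the character $mx$. The coefficient $\theta_{x}$ determines
$\theta_{x+y}$ for $y\in Y$, and there is no other relation. Thus
$$V_{m}=\bigoplus_{x\in\frac1mM/Y}V_{m,x},$$
with summands of equal dimension. There is a rational quadratic polynomial
$\tilde Q$, with quadratic part $Q$, such that
$$\nu(\theta_{x}):=(\text{valuation of $\theta_{x}$ on the good model of }B)
-m\tilde Q(x)$$
depends only on $x$ modulo $Y$.

Give $L$ its canonical (cubical) metric. For $P\in G(\mathbb{K})$, let $v_{P}$
be the valuation of a section at $P$ in this metric. Tropicalization, followed by
an affine identification, gives a surjection $z\colon G(\mathbb{K})\to M_{\Q}$
with the following properties.
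\begin{itemize}
\item[(U1)] We have $v_{P}(\theta_{x})\ge\nu(\theta_{x})+mQ(x-z(P))$. If
$m\ge 2$, then for given $P$ and $x$ equality holds for some
$\theta\in V_{m,x}$ with $\nu(\theta_{x})=0$. This is because the twists of
$N^{m}$ are base point free on the reduction of $B$.
\item[(U2)] The canonical skeleton consists of the valuations
$$v_{z}(\theta)=\min_{x}\{\nu(\theta_{x})+mQ(x-z)\},\qquad z\in M_{\R}/Y.$$
For rational $z$ we have $v_{z}=\min\{v_{P}\mid z(P)=z\}$.
\end{itemize}
By \cite[Proposition 4.3.2]{HN}, the canonical skeleton is the essential
skeleton. So essential components correspond to rational points $z$.

For a continuous $Y$-periodic function $\eta$ on $M_{\R}$ with rational values on
$M_{\Q}$, put
$$\Lambda_{m}[\eta]=\{\theta\in V_{m}\mid
\nu(\theta_{x})\ge m\eta(x)\text{ for all }x\}.$$
By (U2), a $Y$-periodic set of conditions $v_{z}(\theta)\ge mf(z)$ defines the
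graded system $\Lambda_{\bullet}[\eta]$ with
\begin{equation}\label{leg}
\eta(x)=\sup_{z}\{f(z)-Q(x-z)\}.
\end{equation}
We take $\Lambda^{0}_{m}=\Lambda_{m}[0]$ as reference lattices. Then
$$H_{m}(\eta):=H_{m}(\Lambda_{\bullet}[\eta])
=\langle\eta\rangle_{m}-\langle\eta\rangle_{\infty},$$
where now $\langle\ \rangle_{m}$ is the mean over $\frac1mM/Y$ and
$\langle\ \rangle_{\infty}$ is the mean over $M_{\R}/Y$.

\subsection{The limit for a fixed exponent}

Let $f_{m}(z)=\min_{x\in\frac1mM}Q(x-z)$, and let $\eta_{m}$ be its transform
\eqref{leg}. The function $x\mapsto f_{m}(z)+Q(x)-Q(x-z)$ is the largest affine
function with its slope which lies below $Q$ on $\frac1mM$. Hence $\eta_{m}+Q$
is the largest convex function which agrees with $Q$ on $\frac1mM$. In particular
$$\eta_{m}(x)=m^{-2}\eta_{1}(mx),\qquad
H_{m}(\eta_{m})=-m^{-2}\langle\eta_{1}\rangle_{\infty}.$$
The domains of linearity of $\eta_{1}+Q$ are the {\it Delaunay cells} of $Q$.
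They are polytopes with vertices in $M$.

The next proposition is essentially known (cf.\ \cite{AN, Nak}, and \cite{Goto}
for the totally degenerate case). We prove it in the form we need.

\begin{Prop}\label{del}
Let $m\ge 3$. Then $Z(\Lambda^{0}_{m})$ is Chow semistable. The reduced model
$\mathcal{D}_{m}$ obtained from $\X_{\Lambda^{0}_{m}}$ by base change and
normalization has lattices $\Lambda_{jm}[\eta_{m}]$. In particular,
$\min h_{m}=H_{m}(\eta_{m})$.
\end{Prop}

\begin{proof}
By (U1) and (U2), $\Lambda^{0}_{m}$ consists of the sections with $v_{P}\ge 0$
for all $P$. An element of the theta group of $L^{m}$ multiplies the cubical
metric by a constant, so elements of finite order preserve $\Lambda^{0}_{m}$. The
theta group has a finite subgroup acting irreducibly on $V_{m}$. Since the residue
characteristic is zero, this subgroup acts irreducibly on
$\Lambda^{0}_{m}\otimes\C$, and it preserves $Z(\Lambda^{0}_{m})$. By Kempf's
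theorem \cite{Kem}, the stabilizer of an unstable cycle preserves a nontrivial
flag. So $Z(\Lambda^{0}_{m})$ is semistable.

Next we claim that
$$\min\{v_{P}(\theta)\mid\theta\in\Lambda^{0}_{m}\}=mf_{m}(z(P)).$$
The inequality $\ge$ follows from (U1). Put $z=z(P)$, take a point
$x\in\frac1mM$ nearest to $z$, and take $\theta\in V_{m,x}$ as in (U1). For
$0\ne y\in Y$ we have $Q(x+y/m-z)\ge Q(x-z)$, so strict convexity gives
$Q(x+y-z)>Q(x-z)$. Hence the term $\theta_{x}$ strictly dominates at $P$, and the
claim follows.

A section $\theta\in V_{jm}$ extends to $\mathcal{D}_{m}$ if and only if it is
integral at every point $P$. By the claim, this means
$v_{P}(\theta)\ge jmf_{m}(z(P))$ for all $P$. By (U2), it is equivalent to
$\theta\in\Lambda_{jm}[\eta_{m}]$. Normalization preserves $\mu_{\infty}$, and
$\Lambda_{m}[\eta_{m}]=\Lambda^{0}_{m}$. So
$h_{m}(\Lambda^{0}_{m})=H_{m}(\eta_{m})$, and this is the minimum by
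Lemma~\ref{min}.
\end{proof}

\subsection{The criterion}

Steps~\ref{s1} and \ref{s3} below reprove the equivalence, due to Erdahl and
Ryshkov \cite{ER}, between matroidal forms and Delaunay decompositions cut out by
hyperplanes.

\begin{proof}[Proof of Theorem~\ref{B}]
The implication \eqref{B2}$\Rightarrow$\eqref{B1} is trivial.

\begin{Stp}\label{s1}
We prove \eqref{B3}$\Rightarrow$\eqref{B2}. Let $Q=\sum\lambda_{i}w_{i}^{2}$ be
matroidal. Put $\beta(s)=\{s\}(1-\{s\})$, where $\{s\}$ is the fractional part.
The function $\sum\lambda_{i}(w_{i}^{2}+\beta(w_{i}))$ is convex and equals $Q$ on
$M$. It is affine on each chamber of the arrangement $\{w_{i}\in\Z\}$, and the
vertices of these chambers lie in $M$. So it equals $\eta_{1}+Q$. Thus
$$\eta_{1}=\sum\lambda_{i}\beta(w_{i}),$$
and the Delaunay cells are the chambers.

The mean of $\beta$ is $\frac16$ over $\R/\Z$, and $\frac16(1-j^{-2})$ over
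$\frac1j\Z/\Z$. Each $w_{i}$ is primitive. So for $m=3j$,
$$H_{m}(\eta_{3})=-\frac19\cdot\frac{\sum\lambda_{i}}{6j^{2}}
=-\frac{\sum\lambda_{i}}{6m^{2}}=H_{m}(\eta_{m}).$$
For large $j$, the left hand side is $h_{m}(\Lambda_{m}(\mathcal{D}_{3}))$. By
Proposition~\ref{del} and the equality case of Lemma~\ref{min}, the model
$\mathcal{D}_{3}$ is asymptotically semistable.
\end{Stp}

\begin{Stp}\label{s2}
Assume \eqref{B1}. We show that the Delaunay decomposition is a hyperplane
arrangement.

The model of Proposition~\ref{ess} has lattices $\Lambda_{m}[\eta]$, where $\eta$
is given by \eqref{leg} with $z$ running over finitely many rational $Y$-orbits.
So $\eta+Q$ is convex and piecewise affine. Its corner locus consists of finitely
many $Y$-orbits of $(r-1)$-dimensional rational polytopes, which we call
{\it walls}. For infinitely many $m$ we have $H_{m}(\eta)\le H_{m}(\eta_{m})$.

For such $m$, let $\bar\eta$ be the average of the translates of
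$\eta-\langle\eta\rangle_{m}$ by the group $\frac1mM/Y$. Then $\bar\eta$ vanishes
on $\frac1mM$. Also $\bar\eta+Q$ is convex, because a translate of $Q$ differs
from $Q$ by an affine function. Hence $\bar\eta\le\eta_{m}$. On the other hand,
$$\langle\bar\eta\rangle_{\infty}=-H_{m}(\eta)\ge-H_{m}(\eta_{m})
=\langle\eta_{m}\rangle_{\infty}.$$
Therefore $\bar\eta=\eta_{m}$.

Corners of convex functions cannot cancel in a sum. So the corner locus of
$\eta_{m}+Q$ is the union of all translates of the walls by $\frac1mM$. The walls
do not depend on $m$. If a wall spans the rational hyperplane $\{w=c\}$ and $m$ is
large, then its translates by $\frac1m(M\cap\ker w)$ cover that hyperplane.
Hence the corner locus of $\eta_{m}+Q$ is a union of rational hyperplanes. By
scaling, so is that of $\eta_{1}+Q$.
\end{Stp}

\begin{Stp}\label{s3}
We deduce \eqref{B3}. Each hyperplane of this arrangement contains a vertex of a
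Delaunay cell, hence a point of $M$. By periodicity, the arrangement is
$\{w_{i}\in\Z\}$ for finitely many primitive $w_{i}\in{\rm Hom}(M,\Z)$. Take $r$
linearly independent $w_{i}$. Any point at which they are all integers is a
vertex, so it lies in $M$. Thus they form a basis.

For $\xi\in M_{\R}$, the distribution $\partial_{\xi}^{2}(\eta_{1}+Q)$ equals
$\sum_{i}w_{i}(\xi)^{2}\tau_{i}$. Here $\tau_{i}$ is a nonzero positive periodic
measure on $\{w_{i}\in\Z\}$, independent of $\xi$. Take means over $M_{\R}/M$. The
periodic function $\eta_{1}$ contributes zero, and we get
$Q(\xi)=\sum\lambda_{i}w_{i}(\xi)^{2}$ with $\lambda_{i}>0$.
\end{Stp}

\begin{Stp}
A Euclidean lattice of rank $r\le 3$ has an obtuse superbase \cite{CS}. That is,
it has generators $v_{0},\dots,v_{r}$ with sum zero such that
$$Q\Bigl(\sum x_{i}v_{i}\Bigr)=\sum_{i<j}p_{ij}(x_{i}-x_{j})^{2},
\qquad p_{ij}\ge 0.$$
Any $r$ independent forms $x_{i}-x_{j}$ are a basis, so $Q$ is matroidal.

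Finally, let $E$ be an elliptic curve over $K$ with multiplicative reduction.
Polarize $E^{4}$ by the Cartan matrix $C$ of type $D_{4}$. Then $Q$ is
proportional to $C^{-1}$, so $(M,Q)$ is similar to $D_{4}^{*}$, hence to $D_{4}$.
Its Delaunay cells are regular cross-polytopes with dihedral angle $2\pi/3$. So
exactly three cells meet along each face of codimension two, which cannot happen
in a hyperplane arrangement. By Step~\ref{s1}, $Q$ is not matroidal. Taking the
product with a constant polarized abelian variety does not change $(M,Q)$, and
gives examples in all dimensions at least $4$.
\end{Stp}
\end{proof}

\begin{Rem}
By \cite[Theorem A]{MV}, the matroidal cones are exactly the cones common to the
perfect cone and the second Voronoi decompositions. They include the cones which
arise from stable curves. So Theorem~\ref{B} gives asymptotically semistable
models for all degenerating Jacobians of smooth curves.
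\end{Rem}

\section{Balanced metrics on a quartic degeneration}\label{sec5}

A lattice $\Lambda\subset V_{m}$ defines a Fubini-Study metric on $L^{\rm an}$,
namely the model metric of $\X_{\Lambda}$. The {\it non-archimedean balanced
metrics} of level $m$ (cf.\ \cite{Zh, Goto}) are those given by lattices of
minimal Chow height. For a maximal degeneration, the {\it non-archimedean
Calabi-Yau metric} is the solution \cite{BFJ} of the Monge-Amp\`ere equation for
the Lebesgue measure on the essential skeleton.

\begin{proof}[Proof of Theorem~\ref{C}]
Let $Z$ be the union of the four coordinate planes, embedded by $\OO(m)$. Its
coordinates are indexed by the set $\mathcal{B}$ of the $2m^{2}+2$ lattice points
on the boundary of the $m$-th dilate of the standard tetrahedron. The torus
$(\C^{*})^{4}$ preserves $Z$ and acts on the coordinates by distinct characters.
The symmetric group $S_{4}$ also preserves $Z$.

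For $u\colon\mathcal{B}\to\R$, let $\bar u$ be its convex envelope on each of the
four faces, and let $\langle\bar u\rangle_{\infty}$ be the mean of $\bar u$ over
the boundary. By the description of Chow polytopes of toric varieties \cite{KSZ},
the Hilbert-Mumford weight of $Z$ for the diagonal weights $u$ is a positive
multiple of
$$w(u)=\frac{1}{2m^{2}+2}\sum_{p\in\mathcal{B}}u(p)-\langle\bar u\rangle_{\infty}.$$
We estimate this by a triangulation, as is done for toric surfaces in \cite{LLSW}.

Let $u$ be $S_{4}$-invariant, normalized to vanish at the four vertices. Then
$\bar u\le 0$. The standard triangulation has $4m^{2}$ triangles, and each point of
$\mathcal{B}$ other than the four vertices lies on six of them. By convexity,
$$\langle\bar u\rangle_{\infty}\le\frac{\sum_{p}\bar u(p)}{2m^{2}}
\le\frac{\sum_{p}\bar u(p)}{2m^{2}+2}\le\frac{\sum_{p}u(p)}{2m^{2}+2}.$$
Equality throughout forces $u=0$. So $w(u)>0$ for every non-constant invariant $u$.

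It follows that the norm of the Chow form of $Z$ attains a minimum among the
diagonal $S_{4}$-invariant hermitian forms of determinant one. At this minimum, the
moment map is invariant under $(S^{1})^{4}$ and $S_{4}$. So it is itself diagonal
and $S_{4}$-invariant, and minimality forces it to vanish. By the Kempf-Ness theorem
\cite{KN}, $Z$ is polystable.

Now let $\Lambda\subset V_{m}$ have minimal height. The cycle $Z$ is a limit of $X$,
so $Z(\Lambda)$ is semistable by Lemma~\ref{min}. Both cycles have the same image in
the GIT quotient, since the quotient is separated. Hence $Z$ lies in the orbit
closure of $Z(\Lambda)$. Being a sum of five nonzero effective cycles is a closed
condition on the Chow variety. So $Z(\Lambda)$ has at most four components, counted
with multiplicity, and the central fiber of the normalization of $\X_{\Lambda}$ also
has at most four components.

Thus the Monge-Amp\`ere measure of any balanced metric, of any level, is supported
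on at most four points. Since $X^{\rm an}$ is compact, the same holds for any weak
limit of such measures. The Monge-Amp\`ere operator is continuous under uniform
convergence of semipositive metrics \cite{BFJ}. The measure of the Calabi-Yau metric
is the Lebesgue measure on a two-dimensional sphere, so this metric is not a uniform
limit of balanced metrics.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[AN]{AN} V.~Alexeev, I.~Nakamura,
On Mumford's construction of degenerating abelian varieties,
Tohoku Math. J. 51 (1999).

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan,
Existence of minimal models for varieties of log general type,
J. Amer. Math. Soc. 23 (2010).

\bibitem[BlL]{BlL} H.~Blum, Y.~Liu,
Valuative independence for Calabi-Yau varieties, arXiv:2604.27890.

\bibitem[BL]{BL} S.~Bosch, W.~L\"utkebohmert,
Degenerating abelian varieties, Topology 30 (1991).

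\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre, M.~Jonsson,
Solution to a non-Archimedean Monge-Amp\`ere equation,
J. Amer. Math. Soc. 28 (2015).

\bibitem[CS]{CS} J.~H.~Conway, N.~J.~A.~Sloane,
Low-dimensional lattices VI. Voronoi reduction of three-dimensional lattices,
Proc. Roy. Soc. London Ser. A 436 (1992).

\bibitem[dJS]{dJS} R.~de Jong, F.~Shokrieh,
Canonical local heights and Berkovich skeleta, arXiv:2405.17826.

\bibitem[Don]{Don} S.~K.~Donaldson,
Scalar curvature and projective embeddings I, J. Differential Geom. 59 (2001).

\bibitem[ER]{ER} R.~M.~Erdahl, S.~S.~Ryshkov,
On lattice dicing, European J. Combin. 15 (1994).

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai,
Degeneration of abelian varieties, Springer (1990).

\bibitem[FRSS]{FRSS} T.~Foster, J.~Rabinoff, F.~Shokrieh, A.~Soto,
Non-Archimedean and tropical theta functions, arXiv:1705.08212.

\bibitem[Fuj]{Fuj} O.~Fujino,
Semi-stable minimal model program for varieties with trivial canonical divisor,
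Proc. Japan Acad. Ser. A 87 (2011).

\bibitem[Go]{Goto} K.~Goto,
Non-Archimedean balanced metrics and their application to totally degenerate
abelian varieties, arXiv:2606.15758.

\bibitem[HN]{HN} L.~H.~Halle, J.~Nicaise,
Motivic zeta functions of degenerating Calabi-Yau varieties, arXiv:1701.09155.

\bibitem[KSZ]{KSZ} M.~Kapranov, B.~Sturmfels, A.~Zelevinsky,
Chow polytopes and general resultants, Duke Math. J. 67 (1992).

\bibitem[Kem]{Kem} G.~Kempf,
Instability in invariant theory, Ann. of Math. 108 (1978).

\bibitem[KN]{KN} G.~Kempf, L.~Ness,
The length of vectors in representation spaces,
Lecture Notes in Math. 732, Springer (1979).

\bibitem[KM]{KM} F.~Knudsen, D.~Mumford,
The projectivity of the moduli space of stable curves I, Math. Scand. 39 (1976).

\bibitem[LLSW]{LLSW} K.-L.~Lee, Z.~Li, J.~Sturm, X.~Wang,
Asymptotic Chow stability of toric Del Pezzo surfaces, arXiv:1711.10099.

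\bibitem[Li]{Li} Z.~Li,
Chow stability of polarized K3 surfaces with ADE singularities, arXiv:2611.17901.

\bibitem[MV]{MV} M.~Melo, F.~Viviani,
Comparing perfect and 2nd Voronoi decompositions: the matroidal locus,
arXiv:1106.3291.

\bibitem[Mum]{Mum} D.~Mumford,
Stability of projective varieties, Enseign. Math. 23 (1977).

\bibitem[Nak]{Nak} I.~Nakamura,
Stability of degenerate abelian varieties, Invent. Math. 136 (1999).

\bibitem[NX]{NX} J.~Nicaise, C.~Xu,
The essential skeleton of a degeneration of algebraic varieties,
Amer. J. Math. 138 (2016).

\bibitem[Od1]{Od.ops} Y.~Odaka,
Polystable log Calabi-Yau varieties and gravitational instantons, arXiv:2009.13876.

\bibitem[Od2]{Od.gal} Y.~Odaka,
Degenerated Calabi-Yau varieties with infinite components, moduli
compactifications, and limit toroidal structures, arXiv:2011.12748.

\bibitem[WX]{WX} X.~Wang, C.~Xu,
Nonexistence of asymptotic GIT compactification, Duke Math. J. 163 (2014),
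arXiv:1212.0173.

\bibitem[Yau]{Yau} S.-T.~Yau,
On the Ricci curvature of a compact K\"ahler manifold and the complex
Monge-Amp\`ere equation I, Comm. Pure Appl. Math. 31 (1978).

\bibitem[Zh]{Zh} S.~Zhang,
Heights and reductions of semi-stable varieties, Compositio Math. 104 (1996).

\end{thebibliography}

\end{document}
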